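\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thmi}{Theorem}
\renewcommand{\thethmi}{\Alph{thmi}}
\newtheorem{cori}[thmi]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\XX}{\mathcal X}
\newcommand{\CC}{\mathcal C}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\UU}{\mathcal U}
\newcommand{\VV}{\mathcal V}
\newcommand{\WW}{\mathcal W}
\newcommand{\fS}{\mathfrak S}
\newcommand{\gate}{\mathfrak g}
\newcommand{\tr}{\pitchfork}
\newcommand{\ep}{\epsilon}
\newcommand{\Aut}{\mathrm{Aut}}

\begin{document}

\title[Stable cubulations without colors]{Stable cubulations and stable cylinders without colors}
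\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Durham, Minsky and Sisto showed that hulls of finite sets in a colorable hierarchically hyperbolic space have cubical models that are stable under perturbing or enlarging the set. We prove this for every hierarchically hyperbolic space. For sets of $k$ points we delete only $O(k)$ hyperplanes, which is the optimal order. As applications, all hierarchically hyperbolic groups are asymptotically CAT(0), and all hyperbolic groups have globally stable cylinders, which answers a question of Rips and Sela. We also construct a coarse median space that has cubical models but no stable ones.
\end{abstract}

\maketitle

\section{Introduction}

In a hierarchically hyperbolic space (HHS), the hull of a finite set is modeled by a finite CAT(0) cube complex, by a theorem of Behrstock--Hagen--Sisto \cite{BHS21}. Durham--Minsky--Sisto \cite{DMS23} made these models \emph{stable}: a bounded perturbation of the set changes boundedly many hyperplanes. They later proved that enlarging the set corresponds, up to boundedly many hyperplanes, to a convex embedding \cite[Theorem 2.1]{DMS25}. This is the strongest previous result that we know of; see also \cite{Dur25}.

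Both theorems assume that the HHS is \emph{colorable}, meaning that its domains split equivariantly into finitely many pairwise transverse families. Hagen \cite{Hag} found a hierarchically hyperbolic group with no colorable structure. We remove the hypothesis and determine how many hyperplanes have to change. Theorem \ref{thm:main} is the precise form of the following statement.

\begin{thmi}\label{A}
In any HHS, hulls of sets of at most $k$ points have coarsely equivariant cubical models of bounded dimension, with multiplicative constant independent of $k$. Moving each point by at most $1$ gives an isomorphism of models, and enlarging the set gives a convex embedding, in each case after deleting $O(k)$ hyperplanes. The order $k$ is optimal.
\end{thmi}

In \cite{DMS23,DMS25} the multiplicative constant and the number of deletions are unspecified functions of $k$, so the quantitative part is new also for mapping class groups.

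\subsection{Applications}

Bicombings and barycenters, the original applications in \cite{DMS23}, have been obtained without colorability by other methods \cite{HHP,PZ}. The next statement was proved for colorable HHSs in \cite{DMS25}.

\begin{cori}\label{B}
Every HHS $\XX$ has an $\Aut(\XX,\fS)$-invariant, roughly geodesic metric, quasi-isometric to the given one, in which any $k$ points embed in a CAT(0) space with additive error depending only on $k$ and the HHS. In particular, all asymptotic cones of this metric are CAT(0).
\end{cori}

Rips and Sela \cite[p.~508]{RS} asked whether every torsion-free hyperbolic group has \emph{globally stable cylinders}. These are equivariant thickenings of geodesics that agree exactly, outside boundedly many bounded balls, for as long as the geodesics fellow-travel. Rips and Sela proved this for $C'(1/8)$ groups, Lazarovich--Sageev \cite{LS} for cubulated groups, and Petyt--Spriano--Zalloum \cite{PSZ} for residually finite groups. Our substitute for a coloring also substitutes for residual finiteness.

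\begin{thmi}\label{C}
Every hyperbolic group has globally stable cylinders.
\end{thmi}

\subsection{Cubical models in general}

One might hope that Theorem \ref{A} holds in every space that has cubical models at all, that is, in the strong coarse median spaces of \cite{PZ}. This is false.

\begin{thmi}\label{D}
There is a coarse median space of rank two in which hulls of finite sets have cubical models, but in which the models cannot be chosen stably, even for pairs of points and without equivariance.
\end{thmi}

The example does not have bounded geometry, and we do not know whether there is one that does.

\subsection{Sketch of proofs}

In \cite{DMS23,DMS25}, colorability allows one to apply the results of Bestvina--Bromberg--Fujiwara--Sisto \cite{BBF,BBFS} to each color. After a bounded change of the projections, $\pi_U(y)=\pi_U(z)$ holds exactly whenever a large domain of the same color as $U$ lies between $U$ and both $y$ and $z$. We prove, with no coloring, that this equality can be arranged for all but boundedly many of the relevant $U$.

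We define the new projection to $U$ through sequences of large domains leading away from $U$, in the spirit of the forcing sequences of \cite{BBFS}. Equality can then fail only because of a chain of domains whose sizes are close to the threshold for being large. We let the threshold for $V$, as seen from $U$, depend on how many domains between $U$ and $V$ are still in doubt. Doubtful domains at different places then use different thresholds, so that no $V$ is borderline for two of them. The idea of trying many thresholds goes back to \cite{RS}, and the principle that one obstacle should block only one decision is familiar from distributed computing \cite{BG}.

Many doubtful domains would produce a pattern of chains like the one made by the First-Fit algorithm on a poset. First-Fit uses boundedly many chains on posets of bounded width with no long ladder \cite{KS,BKKMS}. We show that HHSs contain no long ladders and prove the variant of this bound that we need.

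The walls of our cube complexes avoid relative projections, as in \cite{BHS21,DMS23}. However, we build them for pairs of points only, and assemble the walls of a finite set one bipartition at a time. This makes stable trees unnecessary, and each bipartition costs a bounded number of deletions.

\subsection{Outline}

Section \ref{s:back} contains background and the ladder lemma. Section \ref{s:proj} constructs stable projections. We prove Theorem \ref{A} in Section \ref{s:cube}, the applications in Section \ref{s:app}, and Theorem \ref{D} in Section \ref{s:ex}.

\section{Background}\label{s:back}

\subsection{CAT(0) cube complexes}

A \emph{wall} on a set $X$ is a partition into two nonempty halfspaces. It \emph{splits} a subset that meets both. Two walls \emph{cross} if all four intersections of halfspaces are nonempty.

A finite set of walls has a dual CAT(0) cube complex. Its vertices are the choices of one halfspace from each wall such that the chosen halfspaces pairwise intersect, so each point of $X$ determines a vertex. Unless we say otherwise, we use the vertex set with the $\ell^1$ metric, which counts the walls on which two vertices differ. The median is given by majority vote, and the dimension is the largest number of pairwise crossing walls. Forgetting some of the walls defines a \emph{hyperplane deletion map}. A bijection of halfspaces that preserves complements and disjointness induces an isomorphism of dual complexes.

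The linear bound in Theorem \ref{A} uses the following result \cite[Theorem 1.1]{Tom}, which also follows from earlier work of Knill. We use it only to count.

\begin{theorem}\label{thm:crossfree}
For each $r$ there is $C_0$ such that any family of walls on an $n$-element set with no $r+1$ pairwise crossing members has at most $C_0n$ members.
\end{theorem}

\subsection{Hierarchically hyperbolic spaces}

Let $(\XX,\fS)$ be an HHS as in \cite[Definition 1.1]{BHS19}, with geodesic $\delta$-hyperbolic spaces $\CC U$. We write $\sqsubseteq$, $\sqsubset$, $\perp$, $\tr$ for nesting, proper nesting, orthogonality and transversality. The set $\rho^V_U\subset\CC U$ is \emph{defined} if $V\sqsubset U$ or $V\tr U$. In an expression $d_U(\cdot,\cdot)$, a point $x$ stands for $\pi_U(x)$, a domain $V$ stands for $\rho^V_U$, and the distance between two sets is the diameter of their union. As usual, automorphisms are isometries of $\XX$ that permute $\fS$, preserve the relations, and induce isometries $\CC U\to\CC(gU)$ commuting exactly with these projections.

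We use the following consequences of the axioms, for a constant $E\gg\delta+1$.

\begin{itemize}
\item[(H1)] The sets $\pi_U(x)$ and $\rho^V_U$ have diameter at most $E$. Each $\pi_U$ is $(E,E)$-coarsely Lipschitz, with $E$-quasiconvex image.
\item[(H2)] If $U\tr V$, then $\min\{d_U(x,V),d_V(x,U)\}\le E$ for all $x$.
\item[(H3)] If $V\sqsubset U$ and $d_V(x,y)>E$, then every geodesic from $\pi_U(x)$ to $\pi_U(y)$ passes within $E$ of $\rho^V_U$.
\item[(H4)] If $V,W$ are not transverse and $\rho^V_U,\rho^W_U$ are defined, then $d_U(V,W)\le E$.
\item[(H5)] For each $V$ there is $x$ with $d_U(x,V)\le E$ whenever $\rho^V_U$ is defined. If $U\perp V$ and $x,y\in\XX$, there is $z$ with $d_U(x,z),d_V(y,z)\le E$.
\item[(H6)] Given $T,x,y$, there are at most $Ed_T(x,y)+E$ domains $T_i\sqsubset T$ such that every $V\sqsubset T$ with $d_V(x,y)>E$ is nested in some $T_i$.
\item[(H7)] There is a $\sqsubseteq$-maximal domain containing all others. Any set of pairwise non-transverse domains has at most $\chi$ elements, for a constant $\chi$ \cite[Lemma 2.2]{BHS19}.
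\end{itemize}

Here (H4) is an axiom when $V,W$ are nested, and follows from partial realization when $V\perp W$. By (H7) and Ramsey's theorem, a set of domains has bounded size as soon as its pairwise transverse subsets do. We write $r$ for the largest number of pairwise orthogonal domains.

We also need three results from \cite{BHS19}.
\begin{itemize}
\item For all large $\kappa$, the distance $d(x,y)$ agrees with the sum of those $d_U(x,y)$ that are at least $\kappa$, up to multiplicative and additive errors depending on $\kappa$ (Theorem 4.5).
\item There is a coarse median $\mu$ such that each $\pi_U(\mu(x,y,z))$ is uniformly close to the center of the projected triangle (Theorem 7.3).
\item Fix a large $\theta$. The \emph{hull} $H(F)$ is the set of points that project, in every $\CC U$, within $\theta$ of the union of the geodesics between points of $\pi_U(F)$. There is a gate map $\gate_F:\XX\to H(F)$ such that $\pi_U(\gate_Fx)$ is uniformly close to a point of that union nearest to $\pi_U(x)$. The constants do not depend on $F$ (Lemmas 5.5 and 6.2).
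\end{itemize}
A map is \emph{$K$-median} if it preserves medians up to error $K$.

\subsection{Strings and ladders}

Section \ref{s:proj} uses only a part of this structure, which we isolate for the sake of Theorem \ref{C}.

\begin{definition}
A \emph{projection system} consists of sets $\XX$ and $\fS$, a symmetric anti-reflexive relation $\tr$ on $\fS$, metric spaces $\CC U$, and nonempty subsets $\pi_U(x)$ and $\rho^V_U$ (for $V\tr U$) of $\CC U$ of diameter at most $E$, such that:
\begin{itemize}
\item[(P1)] if $U\tr V$, then $\min\{d_U(x,V),d_V(x,U)\}\le E$ for all $x$;
\item[(P2)] if $U,W\tr V$ and $d_V(U,W)>E$, then $U\tr W$ and $d_W(U,V)\le E$;
\item[(P3)] if $U\tr V$, then only finitely many $W\tr U,V$ have $d_W(U,V)>3E$.
\end{itemize}
\end{definition}

An HHS is a projection system after doubling $E$. Indeed, suppose that $d_V(U,W)>2E$. Then $U\tr W$ by (H4). If $x$ is given by (H5) for $U$, then $d_V(x,W)>E$, so $d_W(x,V)\le E$ and $d_W(U,V)\le2E$. For (P3), use (H5) to replace $U,V$ by points, and apply (H6) repeatedly. From now on we assume that (P1)--(P3) hold with the constant $E$.

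A \emph{string} is a sequence $W_0,\dots,W_p$ of domains in which consecutive terms are transverse and $d_{W_j}(W_{j-1},W_{j+1})>5E$ for $0<j<p$.

\begin{lemma}\label{lem:string}
In any projection system the following hold.
\begin{enumerate}
\item The terms of a string are pairwise transverse. They satisfy $d_{W_j}(W_i,W_{j-1})\le E$ for $i<j$, and $d_{W_j}(W_i,W_l)>3E$ for $i<j<l$.
\item Finitely many pairwise transverse domains $U$ with $d_U(x,y)\ge10E$ can be ordered as a string $U_1,\dots,U_m$ such that $d_{U_j}(U_{j-1},x)\le E$, and hence $d_{U_j}(U_i,x)\le2E$ for $i<j$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We induct on $j-i$. If $j-i\ge2$, then $d_{W_{j-1}}(W_i,W_j)>4E$ by induction, and (P2) applies. The last inequality follows by using this for the string and its reverse.

(2) Draw an arrow from $U$ to $V$ if $d_V(U,x)\le E$. By (P1) any two of the domains are joined by an arrow, so there is a directed Hamiltonian path $U_1,\dots,U_m$. Since $d_{U_{j+1}}(U_j,y)\ge9E$, we have $d_{U_j}(U_{j+1},y)\le E$. Hence $d_{U_j}(U_{j-1},U_{j+1})\ge8E$.
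\end{proof}

In an HHS, a \emph{ladder} of length $m$ consists of distinct terms $V_1,\dots,V_m$ of a string, listed in any order, and domains $W_1,\dots,W_m$ with two properties. First, $W_s\tr V_s$ or $W_s\sqsubseteq V_s$. Second, $W_s$ is not transverse to $V_t$ for $t>s$. The next lemma is related to the passing-up arguments of \cite{Dur23}.

\begin{lemma}\label{lem:ladder}
Ladders in an HHS have bounded length.
\end{lemma}

\begin{proof}
Suppose that $p\ge4$ of the $V_s$ are nested in a domain $T$. The nesting is proper, since they are pairwise transverse. Let $s$ be the least of their indices. Then $W_s$ is not orthogonal to $T$ and does not contain $T$, so $\rho^{W_s}_T$ is defined. By (H4), each of the other $p-1$ domains $V_t$ has $d_T(V_t,W_s)\le E$.

Let $V,V'$ be the first and last of these $p-1$ domains in the order of the string, and let $x,x'$ be given by (H5) for $V,V'$. Then $d_T(x,x')\le4E$. The remaining $p-3$ domains have $d_{V_t}(x,x')>E$ by Lemma \ref{lem:string}(1). By (H6), at least $(p-3)/(4E^2+E)$ of them are nested in a single $T'\sqsubset T$. Starting from the maximal domain, this step can be repeated at most $\chi$ times, which bounds $m$.
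\end{proof}

\begin{corollary}\label{cor:containers}
In an HHS there is $m_0$ such that the following hold for all $x,y,z$.
\begin{enumerate}
\item Each $V$ is nested in at most $m_0$ domains $U$ with $d_U(x,y)\ge10E$.
\item At most $m_0$ domains $U$ with $d_U(x,y),d_U(x,z)\ge10E$ contain some $V\sqsubseteq U$ with $d_V(y,z)>2E$.
\end{enumerate}
\end{corollary}

\begin{proof}
It suffices to bound strings $U_1,\dots,U_m$ of such domains, ordered as in Lemma \ref{lem:string}(2). In (1), taking $W_s=V$ for all $s$ gives a ladder. In (2), choose $W_s\sqsubseteq U_s$ with $d_{W_s}(y,z)>2E$. Suppose that $W_s\tr U_t$ with $t>s$. Then $d_{U_t}(W_s,x)\le3E$ by (H4), so $d_{U_t}(W_s,y)$ and $d_{U_t}(W_s,z)$ exceed $E$. Now (H2) gives $d_{W_s}(y,z)\le2E$, which is false. So again we have a ladder.
\end{proof}

\section{Stable projections}\label{s:proj}

Fix a projection system and a constant $K_0\ge10E$. The main result of this section is Theorem \ref{thm:proj}, which we state after two definitions. Put
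\[
P(U,y)=\{V\tr U:\ d_V(U,y)\ge K_0\}.
\]
We think of these as the large domains between $U$ and $y$. By (P1), each $V\in P(U,y)$ has $d_U(V,y)\le E$. For transverse $V,W\in P(U,y)$, write $V<W$ if $d_V(W,y)\le E$.

\begin{lemma}\label{lem:order}
\begin{enumerate}
\item The relation $<$ is a partial order on $P(U,y)$ in which distinct elements are comparable exactly when they are transverse. If $V<W$, then $d_W(U,V)\le E$ and $d_V(U,W),d_W(V,y)\ge K_0-E$. Finite chains are strings.
\item The orders on $P(U,y)$ and $P(U,y')$ agree on their intersection. If $W,W'$ are transverse and both below $V$, then $W<W'$ if and only if $d_W(W',V)\le2E$.
\item If $W\in P(U,y)\cap P(U,y')$, then $d_U(y,y')\le2E$, and $d_V(y,y')\le2E$ for all $V<W$ in $P(U,y)$.
\item If $V\in P(U,y)$, $W\tr U,V$ and $d_W(U,V)\ge K_0+E$, then $W\in P(U,y)$ and $W<V$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Transverse elements are comparable by (P1). If $V<W$, then $d_V(U,W)\ge K_0-E$, so $d_W(U,V)\le E$ by (P2), and so $d_W(V,y)\ge K_0-E$. In particular $W<V$ fails. If $V<W<Z$, then $d_W(V,Z)\ge K_0-2E>5E$. By (P2), $V\tr Z$ and $d_Z(U,V)\le2E$. This excludes $Z<V$, so $V<Z$.

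(2) By (1), $V<W$ is equivalent to $d_W(U,V)\le E$, which does not involve $y$. For the second claim note that $d_W(V,y)\le E$, while $d_W(W',y)$ is at most $E$ if $W<W'$ and at least $K_0-E$ otherwise.

(3) Both $d_U(W,y)$ and $d_U(W,y')$ are at most $E$. If $V<W$, then $d_W(V,y')\ge K_0-E$, so $d_V(W,y')\le E$.

(4) By (P2), $d_V(W,y)\ge K_0-E$. Hence $d_W(V,y)\le E$ and $d_W(U,y)\ge K_0$.
\end{proof}

\begin{definition}
An \emph{obstruction of height $n$} in $P(U,y)$ consists of disjoint chains $C_1,\dots,C_n$ and elements $u_i\in C_i$ with $u_1<\dots<u_n$, subject to the following condition. For all $i<j$ and $V\in C_j$ there is a domain $W$, not transverse to $V$, such that either
\begin{itemize}
\item[($\alpha$)] $W\in C_i$, or
\item[($\beta$)] $W$ is transverse to every element of $C_i$, and to no $V'\ge V$ in $C_i\cup\dots\cup C_n$.
\end{itemize}
We call $W$ a \emph{witness} for $(i,V)$.
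\end{definition}

\begin{theorem}\label{thm:proj}
Suppose that no $P(U,y)$ contains an obstruction of height $n$, and let $K_1=K_0+10E(n+2)$. Then there are sets $S_U(y)\subset\XX$, equivariant under all automorphisms of the system, with the following properties.
\begin{enumerate}
\item We have $y\in S_U(y)$, and $d_U(y_0,y)\le2E$ for all $y_0\in S_U(y)$.
\item For any $x,y,z$, a pairwise transverse set of domains $U$ with
\[
d_U(x,y),\,d_U(x,z)\ge K_1+E\qquad\text{and}\qquad S_U(y)\ne S_U(z)
\]
has at most $n+2$ elements.
\end{enumerate}
\end{theorem}

We prove this in Subsections \ref{ss:thresholds} and \ref{ss:relays}, and verify the hypothesis for HHSs in Subsection \ref{ss:ff}.

\subsection{Choosing the thresholds}\label{ss:thresholds}

For $U\tr V$, let $\ell(U,V)$ be the greatest length of a string from $U$ to $V$. It is finite by (P3) and Lemma \ref{lem:string}(1). That lemma also shows that
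\begin{equation}\label{eq:shorter}
W\tr U,V\text{ and }d_W(U,V)>6E\ \Longrightarrow\ \ell(U,W),\,\ell(W,V)<\ell(U,V),
\end{equation}
because a string from $U$ to $W$ can be extended by $V$, and symmetrically.

By recursion on $\ell(U,V)$ we will define an integer $\nu(U,V)\in[0,n]$, and with it a threshold
\[
\tau(U,V)=K_0+10E\,(n+1-\nu(U,V))\in[K_0+10E,\ K_1-10E].
\]

Let $V\in P(U,y)$. We say that $U$ is \emph{unsettled at $(V,y)$} if there is a possibly empty chain $C\subset P(U,y)$ such that:
\begin{itemize}
\item[(a)] every $W\in C$ with $W<V$ has $|d_W(U,y)-\tau(U,W)|\le2E$;
\item[(b)] every $W<V$ in $P(U,y)$ with $d_W(U,y)>\tau(U,W)+2E$ is non-transverse to some element of $C$.
\end{itemize}
The same chain then shows that $U$ is unsettled at $(V',y)$ for every $V'<V$.

For $U\tr V$, write $U\to_VU'$ if $U'\tr U$ and there is $y$ such that $d_{U'}(U,y)\ge K_1$, $V\in P(U',y)$, and $U'$ is unsettled at $(V,y)$. Define
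\[
\nu(U,V)=\max\{\nu(U',V)+1:\ U\to_VU'\},
\]
with value $0$ if there is no such $U'$.

This definition refers only to pairs with smaller $\ell$. Indeed, $d_{U'}(U,V)\ge K_1-E$, and every $W<V$ in $P(U',y)$ has $d_W(U',V)\ge K_0-E$. So \eqref{eq:shorter} gives $\ell(U',W)<\ell(U',V)<\ell(U,V)$. The next proposition completes the recursive step.

\begin{proposition}\label{prop:index}
If $\nu\le n$ on all pairs with smaller $\ell$, then $\nu(U,V)\le n$.
\end{proposition}

\begin{proof}
Otherwise there is a sequence $U=U_0\to_VU_1\to_V\dots\to_VU_{n+1}$. Let $y_j$ and $\widehat C_j\subset P(U_j,y_j)$ be the point and the chain provided by $U_{j-1}\to_VU_j$. We have $d_{U_j}(V,y_j)\le E$, so $d_{U_j}(U_{j-1},V)\ge K_1-E$. By (P2), $d_{U_{j-1}}(U_j,V)\le E$. Thus $U_0,\dots,U_{n+1}$ is a string, and Lemma \ref{lem:string}(1) gives
\begin{equation}\label{eq:big}
d_{U_j}(U_i,y_j)\ge K_1-E\qquad(i<j).
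\end{equation}
Put $C_j=\{U_j\}\cup\{W\in\widehat C_j:W<V\}$.

\smallskip\noindent\emph{Claim.} If $1\le i<j$ and $W\in C_j$, then $W$ lies below $V$ in $P(U_i,y_i)$, and $d_W(U_i,y_i)>\tau(U_i,W)+2E$.
\smallskip

If $W=U_j$, then $d_W(U_i,V)\ge K_1-2E$ by \eqref{eq:big}. So Lemma \ref{lem:order}(4) applies, and $d_W(U_i,y_i)\ge K_1-3E$, which suffices.

Now let $W\in\widehat C_j$ with $W<V$, and let $1\le l<j$. Since $d_{U_j}(W,y_j)\le E$, inequality \eqref{eq:big} and (P2) give $W\tr U_l$ and $d_W(U_l,U_j)\le E$. Using (a) and $d_W(V,y_j)\le E$, we get
\[
d_W(U_l,V)\ge\tau(U_j,W)-4E\ge K_0+E.
\]
By Lemma \ref{lem:order}(4), $W$ lies below $V$ in $P(U_l,y_l)$. This holds for $l=j$ as well. So $U_l$ is unsettled at $(W,y_l)$ for all $1\le l\le j$, and therefore $U_i\to_WU_{i+1}\to_W\dots\to_WU_j$. The pairs $(U_l,W)$ have smaller $\ell$ than $(U,V)$, so $\nu$ is already defined on them, and $\nu(U_i,W)>\nu(U_j,W)$. Hence
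\[
d_W(U_i,y_i)\ge d_W(U_i,V)-E\ge\tau(U_j,W)-5E\ge\tau(U_i,W)+5E.
\]
This proves the claim.

We show that $C_2,\dots,C_{n+1}$, with $u_j=U_j$, form an obstruction of height $n$ in $P(U_1,y_1)$. By the claim, these sets lie below $V$ in that poset. Fix $i\ge2$. The elements of $(C_i\setminus\{U_i\})\cup C_{i+1}\cup\dots\cup C_{n+1}$ also lie below $V$ in $P(U_i,y_i)$, and the two orders agree on them by Lemma \ref{lem:order}(2). Each such element $W$ has $d_{U_i}(W,V)\le2E$, so $U_i<W$ in $P(U_1,y_1)$. Thus each $C_i$ is a chain and $U_2<\dots<U_{n+1}$. The chains are disjoint by the claim and (a).

Finally, let $2\le i<j$ and $W\in C_j$. By the claim and (b), some $Z\in\widehat C_i$ is not transverse to $W$. If $Z<V$ in $P(U_i,y_i)$, then $Z\in C_i$, which is ($\alpha$). Otherwise $Z\notin C_i$, and $Z$ is transverse to $U_i$ and to the rest of $C_i$. Consider $W'\ge W$ in $C_i\cup\dots\cup C_{n+1}$. In $P(U_i,y_i)$ we cannot have $Z<W'$, since then $Z<V$. Nor can we have $W'<Z$, since then $W<Z$. So $Z$ is not transverse to $W'$, which is ($\beta$). This contradicts the hypothesis of Theorem \ref{thm:proj}.
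\end{proof}

\subsection{Relays}\label{ss:relays}

A \emph{relay for $U$ from $y_0$ to $y$} is a sequence
\[
y_0,V_1,y_1,\dots,V_p,y_p=y\qquad(p\ge0)
\]
of points and domains such that $V_i\in P(U,y_{i-1})$ and $d_{V_i}(U,y_i)>\tau(U,V_i)$ for $1\le i\le p$, and $V_i<V_{i+1}$ in $P(U,y_i)$ for $1\le i<p$. Let $S_U(y)$ be the set of all $y_0$ from which there is a relay to $y$. No choices have been made, so these sets are equivariant.

Given a relay, downward induction on $i$ using Lemma \ref{lem:order}(3) shows that $d_{V_i}(y_i,y)\le2E$, and hence that $V_i\in P(U,y)$. So $V_1<\dots<V_p$ is a chain in $P(U,y)$. Applying Lemma \ref{lem:order}(3) to $V_1$ gives $d_U(y_0,y)\le2E$. This proves Theorem \ref{thm:proj}(1).

\begin{lemma}\label{lem:relay}
If $V\in P(U,y)\cap P(U,z)$ and $S_U(y)\not\subset S_U(z)$, then $U$ is unsettled at $(V,y)$.
\end{lemma}

\begin{proof}
Take a relay to $y$ from some $y_0\notin S_U(z)$, and let $C=\{V_1,\dots,V_p\}$. Recall that $d_W(y,z)\le2E$ for every $W<V$ in $P(U,y)$.

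Suppose that $V_i<V$. Then $d_{V_i}(U,z)\le\tau(U,V_i)$, as otherwise $y_0,\dots,V_i,z$ would be a relay. On the other hand, $d_{V_i}(U,y_i)>\tau(U,V_i)$. Both $z$ and $y_i$ project within $2E$ of $y$, so (a) holds.

Suppose that $W$ violates (b). Then $d_W(U,z)>\tau(U,W)$, and $W$ is comparable to every $V_i$. Let $i$ be the number of elements of $C$ below $W$. If $i=p$, then $y_i=y$. If $i<p$, then $W<V_{i+1}$ and $V_{i+1}\in P(U,y_i)$, so $d_W(y,y_i)\le2E$. In both cases $W\in P(U,y_i)$, and $V_i<W$ there if $i\ge1$. So $y_0,\dots,V_i,y_i,W,z$ is a relay, a contradiction.
\end{proof}

To prove Theorem \ref{thm:proj}(2), order $m\ge3$ such domains as in Lemma \ref{lem:string}(2) and put $V=U_m$. Then $d_{U_j}(U_{j-1},y)$ and $d_{U_j}(U_{j-1},z)$ are at least $K_1$, and $V\in P(U_j,y)\cap P(U_j,z)$ for $j<m$. By Lemma \ref{lem:relay}, each $U_j$ with $j<m$ is unsettled at $(V,y)$ or at $(V,z)$. Therefore $U_1\to_V\dots\to_VU_{m-1}$, and $m-2\le\nu(U_1,V)\le n$. \qed

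\subsection{Bounding obstructions}\label{ss:ff}

The following argument adapts the First-Fit bound of \cite{KS,BKKMS} to allow witnesses of type ($\beta$).

\begin{proposition}\label{prop:ff}
In an HHS, obstructions have bounded height.
\end{proposition}

\begin{proof}
Choose $m$ so that there is no ladder of length $m$. Put $q_0=1$ and $q_{s+1}=\chi\,m^2(q_s+1)^2$. Suppose that there is an obstruction of height $q_{\chi+1}$.

A \emph{stage} consists of a set $I$ of indices, an antichain $A\subset\bigcup_{j>\max I}C_j$, and elements $V_i\in C_i$, for $i\in I$, that are transverse to no element of $A$. We start with $A=\emptyset$ and all the indices. From a stage with $|I|=q_{s+1}$ we will produce one with $|I|=q_s$ and one more element in $A$. After $\chi+1$ steps this contradicts (H7).

By the theorems of Dilworth and Erd\H os--Szekeres, there is a subset $I'\subset I$ of size $m(q_s+1)$ on which $i\mapsto V_i$ is strictly monotone. Divide $I'$ into $m$ consecutive blocks of size $q_s+1$. Let $j$ be the largest index of a block, let $i$ be another index of that block, and let $W_i$ be a witness for $(i,V_j)$. We claim that one of the following holds:
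\begin{itemize}
\item[(i)] $W_i\in C_i$, and $W_i$ lies between $V_i$ and $V_l$ for some $l\in I'$;
\item[(ii)] $W_i\tr V_i$, and $W_i$ is not transverse to $V_l$ for any $l\ge j$ in $I'$.
\end{itemize}
Suppose first that the sequence increases. Then ($\beta$) implies (ii). In case ($\alpha$) we have $V_i<W_i$, since $W_i\le V_i$ would give $W_i<V_j$. If (ii) fails, then $W_i$ is comparable to some $V_l\ge V_j$. As $V_l<W_i$ would give $V_j<W_i$, we get $V_i<W_i<V_l$. If the sequence decreases, then ($\beta$) is impossible because $V_i>V_j$, and case ($\alpha$) is symmetric.

If every block contained an index satisfying (ii), we would have a ladder of length $m$. So in some block every $i\ne j$ satisfies (i). These $W_i$ are transverse to no element of $A$, since an element comparable to $W_i$ is comparable to $V_i$ or to $V_l$. Now add $V_j$ to $A$, replace $I$ by this block without $j$, and replace each $V_i$ by $W_i$.
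\end{proof}

\section{Stable cubulations}\label{s:cube}

This section proves the precise form of Theorem \ref{A}.

\begin{theorem}\label{thm:main}
Let $(\XX,\fS)$ be an HHS. There is a constant $C$, and for each $k$ a constant $K$, such that every nonempty $F\subset\XX$ with $|F|\le k$ can be assigned a triple $(\QQ_F,\Phi_F,\psi_F)$ with the following properties.
\begin{enumerate}
\item $\QQ_F$ is a finite CAT(0) cube complex of dimension at most $r$.
\item $\Phi_F:\QQ_F\to H(F)$ is a $K$-median $(C,K)$-quasi-isometry.
\item $\psi_F:F\to\QQ_F^{(0)}$ satisfies $d(\Phi_F\psi_F(f),f)\le K$.
\end{enumerate}
Suppose further that $|F'|\le k$, that $g\in\Aut(\XX,\fS)$, and that $gF$ lies in the $1$-neighborhood of $F'$. Then there are maps of CAT(0) cube complexes
\[
\QQ_F\xrightarrow{\ \eta\ }\RR\xrightarrow{\ \sigma\ }\RR'\xleftarrow{\ \eta'\ }\QQ_{F'}
\]
and $K$-median $(C,K)$-quasi-isometric embeddings $\Phi_0:\RR\to\XX$ and $\Phi_0':\RR'\to\XX$ with the following properties.
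\begin{enumerate}\setcounter{enumi}{3}
\item The maps $\eta$ and $\eta'$ each delete at most $Ck$ hyperplanes. The map $\sigma$ is a convex embedding, and is an isomorphism if $d_{Haus}(gF,F')\le1$.
\item $\sigma\eta\psi_F(f)=\eta'\psi_{F'}(f')$ whenever $f\in F$, $f'\in F'$ and $d(gf,f')\le1$.
\item Up to error $K$, we have $g\Phi_F=\Phi_0\eta$, $\Phi_{F'}=\Phi_0'\eta'$ and $\Phi_0=\Phi_0'\sigma$.
\end{enumerate}
\end{theorem}

\subsection{Standing assumptions}

Apply Theorem \ref{thm:proj} and Proposition \ref{prop:ff} with $K_0=10E$, and replace $\pi_U(y)$ by $\pi_U(S_U(y))$, which has diameter at most $4E$. Next, as in \cite{DMS23}, replace $\CC U$ by the intersection graph of its nonempty subsets of diameter at most $4E$, which is uniformly quasi-isometric to it. Both changes are equivariant, and now $\rho^V_U$ and $x_U:=\pi_U(x)$ are points. We keep the original hulls, gates and median.

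After enlarging $E$, everything in Section \ref{s:back} still holds. In addition, Theorem \ref{thm:proj}(2) and Ramsey's theorem give $N_0$ such that
\begin{equation}\label{eq:stable}
\#\{U:\ d_U(x,y)\ge E,\ d_U(x,z)\ge E,\ y_U\ne z_U\}\le N_0\quad\text{for all }x,y,z.
\end{equation}

For $a,b\in\XX$ and $U\in\fS$, define $\beta=\beta^U_{a,b}:\CC U\to[0,d_U(a,b)]$ to be the Gromov product $\beta(w)=(w\,|\,b_U)_{a_U}$. We write $\beta(x)$ for $\beta(x_U)$. This function is $1$-Lipschitz. If $\gamma$ is a geodesic from $a_U$ to $b_U$, then $\beta(\gamma(t))=t$, and $\gamma(\beta(w))$ is coarsely the point of $\gamma$ nearest to $w$. Since $E\gg\delta$, standard hyperbolic geometry gives $\ep\ge10E$, depending only on the HHS, with the following properties.

\begin{itemize}
\item[(B1)] If $w$ is within $E$ of a geodesic $[p,q]$, then $\beta(w)$ is within $\ep$ of the interval between $\beta(p)$ and $\beta(q)$. If $v,w$ are within $E$ of $\gamma$, then $d(v,w)\le|\beta(v)-\beta(w)|+\ep$.
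\item[(B2)] If $\beta(p)\le t\le\beta(q)$ and $\beta(q)-\beta(p)>\ep$, then $[p,q]$ passes within $E$ of $\gamma(t)$.
\item[(B3)] The number $\beta(\mu(x,y,z))$ is within $\ep$ of the median of $\beta(x),\beta(y),\beta(z)$. If $p\in H(F)$, then $\beta(p)$ is within $\ep$ of the interval spanned by $\beta(F)$. If $a,b\in F$, then $|\beta(\gate_Fx)-\beta(x)|\le\ep$.
\item[(B4)] If $t_0=(y_U\,|\,z_U)_{x_U}$, then $\min\{\beta^U_{x,y},t_0\}$ and $\min\{\beta^U_{x,z},t_0\}$ differ by at most $\ep$.
\end{itemize}

Put $M=100\ep$ and $L=20M$. Fix $\kappa\ge2m_0(2L+M)$, large enough for the distance formula, where $m_0\ge1$ comes from Corollary \ref{cor:containers}. None of these constants depends on $k$, and neither will $N_1,N_2,N_3$ below.

\subsection{Cuts for a pair of points}

Let $\UU(a,b)=\{U:d_U(a,b)\ge\kappa\}$, a finite set. For $U\in\UU(a,b)$, the \emph{marks} in $\CC U$ are the points $a_U$, $b_U$, and $\rho^V_U$ for $V\in\UU(a,b)$ with $V\sqsubset U$. By (H3) they lie within $E$ of $\gamma$. Their $\beta$-values divide $[0,d_U(a,b)]$ into intervals, which we call \emph{gaps}.

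The \emph{size} $s(I)$ of a gap $I=[u,v]$ is the least distance between a mark with $\beta\le u$ and a mark with $\beta\ge v$. We use the size because, unlike the length, it depends only on the marks near the gap. By (B1) we have $v-u\le s(I)\le v-u+\ep$. In particular, a minimizing pair of marks has $\beta$-values within $\ep$ of $u$ and $v$.

In $I$ we place $\max\{0,\lfloor(s(I)-2L)/M\rfloor\}$ numbers, spaced exactly $M$ apart and symmetrically about the midpoint. If there are any, the outermost ones are at distance at least $L+\ep$, and less than $L+M$, from the ends of $I$.

Each such number $t$ defines a \emph{cut} $c$, with \emph{domain} $U$, \emph{parameter} $t$, and function $h_c=\beta-t$. Let $\WW(a,b)$ be the set of all cuts. Note that $h_c(a)\le-L$ and $h_c(b)\ge L$. A cut gives a wall on $\XX$ with halfspaces $c^-\supset\{h_c<0\}$ and $c^+\supset\{h_c>0\}$. The points with $h_c=0$ all go to one side, and nothing will depend on which. The construction is equivariant, and exchanging $a$ and $b$ only replaces each $h_c$ by $-h_c$.

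\begin{lemma}\label{lem:count}
The number $|\WW(a,b)|$ agrees with $d(a,b)$ up to uniform multiplicative and additive errors.
\end{lemma}

\begin{proof}
Let $D=\sum_{U\in\UU(a,b)}d_U(a,b)$. Clearly $M|\WW(a,b)|\le D$. A gap containing $j$ cuts has length at most $jM+2L+M$. The total number of gaps is at most the number of pairs $V\sqsubseteq U$ in $\UU(a,b)$. By Corollary \ref{cor:containers}(1), this is at most $m_0|\UU(a,b)|\le m_0D/\kappa$. So $D\le M|\WW(a,b)|+D/2$, and the distance formula completes the proof.
\end{proof}

Let $c,c'$ be cuts, possibly for different pairs of points, with domains $U,V$. If $\rho^V_U$ is defined, put $h_c(c')=h_c(\rho^V_U)$. If $V=U$, put $h_c(c')=h_c(\gamma'(t'))$, where $t'$ is the parameter of $c'$ and $\gamma'$ is a geodesic for its pair. Unless $U\perp V$, at least one of $h_c(c')$ and $h_{c'}(c)$ is defined.

\begin{lemma}\label{lem:locate}
Suppose that $h_c(c')$ is defined.
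\begin{enumerate}
\item Let $|h_{c'}(x)-h_{c'}(x')|>\ep$. If $V=U$, assume also that $x,x'$ are on opposite sides of $c'$. Then $h_c(c')$ is within $\ep$ of the interval between $h_c(x)$ and $h_c(x')$.
\item If $c\ne c'$ both belong to $\WW(a,b)$, then $|h_c(c')|\ge M$, and $|h_c(c')|\ge L$ when $V\ne U$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) A geodesic $[x_U,x'_U]$ passes within $E$ of the point used to define $h_c(c')$. This is (H2) if $V\tr U$, (H3) if $V\sqsubset U$, and (B2) if $V=U$. Now apply (B1).

(2) If $V=U$, then $h_c(c')$ is the difference of the parameters. If $V\sqsubset U$, then $\rho^V_U$ is a mark. If $V\tr U$, then $\rho^V_U$ is within $E$ of $a_U$ or $b_U$ by (H2).
\end{proof}

\begin{lemma}\label{lem:few}
For any finite nonempty $A\subset\XX$, at most $N_1=21r$ cuts $c\in\WW(a,b)$ satisfy $|\max_Ah_c|\le L/2$. The same holds with $\min$ in place of $\max$.
\end{lemma}

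\begin{proof}
Each domain carries at most $L/M+1=21$ such cuts. So it suffices to rule out two such cuts $c,c'$ with distinct domains and with $h_c(c')$ defined. By Lemma \ref{lem:locate}(2), $|h_c(c')|\ge L$.

If $h_c(c')\ge L$, let $x\in A$ maximize $h_{c'}$. Then $h_{c'}(x)-h_{c'}(a)\ge L/2$, while $h_c(x),h_c(a)\le L/2$. If $h_c(c')\le-L$, let $x\in A$ maximize $h_c$. Then $h_{c'}(b)-h_{c'}(x)\ge L/2$, while $h_c(x),h_c(b)\ge-L/2$. Both cases contradict Lemma \ref{lem:locate}(1). For the minimum, exchange $a$ and $b$.
\end{proof}

\subsection{The cube complex}

Let $F$ be finite. For each partition of $F$ into two nonempty sets $A,B$, choose $a\in A$ and $b\in B$, and take the cuts $c\in\WW(a,b)$ with $h_c\le-M$ on $A$ and $h_c\ge M$ on $B$. Let $\WW(F)$ be the set of all cuts obtained in this way. Thus $\WW(\{a,b\})=\WW(a,b)$. Let $\QQ_F$ be the cube complex dual to the corresponding walls on $\XX$, let $\Psi_F:\XX\to\QQ_F$ be the natural map, and put $\psi_F=\Psi_F|_F$.

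\begin{lemma}\label{lem:cross}
Distinct cuts $c,c'\in\WW(F)$ give distinct walls, and these cross if and only if their domains are orthogonal. For distinct $c,c'\in\WW(a,b)$, if $h_c(c')>0$ then $c'^+\subsetneq c^+$, and if $h_c(c')<0$ then $c^+\subsetneq c'^+$.
\end{lemma}

\begin{proof}
If the domains are orthogonal, the walls cross by (H5). Otherwise we may assume that $h_c(c')$ is defined.

We claim that $|h_c(c')|\ge M-\ep$. If not, Lemma \ref{lem:locate}(1) shows that $c'$ separates no two points of $F$ on the same side of $c$. Then $c$ and $c'$ induce the same partition of $F$. So they come from the same chosen pair, contradicting Lemma \ref{lem:locate}(2).

Say $h_c(c')\ge M-\ep$, the other case being symmetric, and let $c\in\WW(a,b)$. Since $|h_{c'}(a)|\ge M$, Lemma \ref{lem:locate}(1) shows that every $x$ with $h_c(x)\le M/2$ is on the same side of $c'$ as $a$. These points include all of $c^-$. They also include some points of $c^+$, because $\pi_U(\XX)$ is $E$-quasiconvex. So $c^-$ is properly contained in the side of $c'$ containing $a$, and all the assertions follow.
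\end{proof}

In particular, $\dim\QQ_F\le r$. By Theorem \ref{thm:crossfree}, it also follows that
\begin{equation}\label{eq:linear}
\WW(F)\text{ induces at most }C_0|Y|\text{ walls on any finite set }Y\subset\XX.
\end{equation}

\subsection{Comparing cuts}

Write $\bar h_c$ for $h_c$ truncated to the range $[-5M,5M]$. The next proposition is the only place where we use \eqref{eq:stable}.

\begin{proposition}\label{prop:match}
There is $N_2$ such that for all $x,y,z$ there is a partial injection $c\mapsto c^*$ from $\WW(x,y)$ to $\WW(x,z)$ with the following properties. It is defined on all but $N_2$ of the cuts with $h_c(z)\ge0$. It preserves domains and the order of the parameters in each domain. Finally, $|\bar h_c-\bar h_{c^*}|\le M$ on $\CC U$, where $U$ is the domain of $c$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:few} it suffices to consider cuts with $h_c(z)\ge6M$. In a domain $U$, write $\beta=\beta^U_{x,y}$, $\beta'=\beta^U_{x,z}$ and $t_0=\beta(z)=\beta'(y)$. The cuts in question have parameter $t\le t_0-6M$.

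Let $c^*$ be the cut of $\WW(x,z)$ with domain $U$ and parameter in $[t-M/2,t+M/2)$, if there is one. Parameters are $M$-separated in both families, so this is well defined, injective and order-preserving. The estimate on $\bar h$ follows from (B4). It remains to bound the number of unmatched cuts. We need only consider $U\in\UU(x,y)$ with $t_0\ge L$, and then $d_U(x,y),d_U(x,z)\ge L$.

Call a domain $V$ \emph{exceptional} if it is counted in \eqref{eq:stable}, and \emph{divergent} if $d_V(y,z)>2E$. Every element of $\UU(x,y)\bigtriangleup\UU(x,z)$ is exceptional or divergent. If no $V\sqsubseteq U$ is exceptional or divergent, then $y_U=z_U$ and the two pairs have the same marks in $\CC U$. In that case all cuts in $U$ are matched. By Corollary \ref{cor:containers}, at most $m_0(N_0+1)$ domains $U$ remain. Fix one of them.

If $U\notin\UU(x,z)$, then $t_0<\kappa$, so there are at most $\kappa/M$ cuts to consider. Otherwise put
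\[
B=\{t_0\}\cup\{\beta(\rho^V_U):V\sqsubset U\text{ exceptional}\},
\]
so that $|B|\le N_0+1$. Let $B^+$ be the union of $[t_0,\infty)$ and the closed $\ep$-neighborhood of $B$. We make two observations.
\begin{itemize}
\item If $w$ is a mark for only one of the two pairs, then $\beta(w),\beta'(w)\in B^+$. Indeed, if $w=\rho^V_U$ with $V$ exceptional, this follows from (B4). Otherwise $w$ is within $E$ of $[y_U,z_U]$ by (H3), and (B1) gives $\beta(w),\beta'(w)\ge t_0-\ep$.
\item If $\beta(w)$ or $\beta'(w)$ is less than $t_0-\ep$, then $|\beta(w)-\beta'(w)|\le\ep$, by (B4).
\end{itemize}
Let $I=[u,v]$ be a gap for $(x,y)$ containing one of our cuts.

Suppose first that $I$ is at distance more than $M$ from $B$. Then every mark of either pair with $\beta$ or $\beta'$ in $[u-2\ep,v+2\ep]$ is a mark of both pairs, and its two values differ by at most $\ep$. So $(x,z)$ has a gap $I'$ whose ends are within $\ep$ of $u$ and $v$. A minimizing pair of marks for either gap is a competitor for the other, so $s(I)=s(I')$. The two gaps therefore contain the same number of cuts, with corresponding parameters within $\ep$. All cuts in $I$ are matched.

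At most $2|B|$ gaps containing cuts come within $M$ of $B$. Ignore the boundedly many cuts in these gaps that are within $2L$ of $B$ or of an end of the gap. If $t<t_0$ is the parameter of any other cut in these gaps, then no mark of $(x,z)$ has $\beta'$-value within $L+M$ of $t$. So $t$ lies between the outermost cuts of a gap of $(x,z)$, and it is matched.
\end{proof}

For disjoint finite sets $A\ni a$ and $B\ni b$, let $\WW(a,b;A,B)$ be the set of $c\in\WW(a,b)$ with $h_c\le0$ on $A$ and $h_c\ge0$ on $B$.

\begin{corollary}\label{cor:class}
Let $a,a'\in A$ and $b,b'\in B$. After discarding at most $N_3=4N_1+4N_2$ cuts from each of $\WW(a,b;A,B)$ and $\WW(a',b';A,B)$, there is a bijection $c\mapsto c^*$ between them such that:
\begin{enumerate}
\item $|h_c|,|h_{c^*}|\ge M$ on $A\cup B$;
\item domains and inclusions between positive halfspaces are preserved;
\item each $p\in\XX$ lies on the same side of $c$ and $c^*$ for all but $N_1$ cuts $c$.
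\end{enumerate}
\end{corollary}

\begin{proof}
By Lemma \ref{lem:few}, all but $2N_1$ cuts of the first set have $|h_c|\ge5M$ on $A\cup B$. To these apply Proposition \ref{prop:match} twice, first replacing $b$ by $b'$ and then, with the pairs reversed, $a$ by $a'$. This gives an injection into the second set, defined on all but $2N_1+2N_2$ cuts, with $|\bar h_c-\bar h_{c^*}|\le2M$. By symmetry, the cardinalities of the two sets differ by at most $2N_1+2N_2$. So the image misses at most $N_3$ cuts.

Item (1) is now clear, and (3) follows from Lemma \ref{lem:few} with $A=\{p\}$. For (2), by Lemma \ref{lem:cross} it suffices to check that the sign of $h_{c_1}(c_2)$ is preserved. For equal domains this holds because the order of the parameters is preserved. For distinct domains it holds because $\bar h_{c_1}(\rho^V_U)=\pm5M$, by Lemma \ref{lem:locate}(2).
\end{proof}

\begin{proposition}\label{prop:overlap}
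Let $F,F'$ be finite sets, with any choices in the definitions of $\WW(F)$ and $\WW(F')$, and put $Y=F\cup F'$. Let $\VV\subset\WW(F)$ consist of the walls that split $F'$, and let $\VV'\subset\WW(F')$ consist of those that split $F$. After discarding at most $2C_0N_3|Y|$ walls from each, there is a bijection between the halfspaces of $\VV$ and of $\VV'$ that preserves complements, disjointness and intersections with $Y$.

The remaining cuts have $|h_c|\ge M$ on $Y$. Each $p\in\XX$ lies on corresponding sides of all but $2C_0N_1|Y|$ corresponding pairs of walls.
\end{proposition}

\begin{proof}
By \eqref{eq:linear}, the walls of $\VV\cup\VV'$ induce at most $2C_0|Y|$ partitions $\{A,B\}$ of $Y$. Each of these splits both $F$ and $F'$. Let $(a,b)$ and $(a',b')$ be the pairs chosen for the induced partitions of $F$ and $F'$, ordered so that $a,a'\in A$.

The walls of $\VV$ that induce $\{A,B\}$ lie in $\WW(a,b;A,B)$. Conversely, the cuts in $\WW(a,b;A,B)$ with $|h_c|\ge M$ on $Y$ belong to $\VV$ and induce $\{A,B\}$. The same is true for $\VV'$. We take the union of the bijections given by Corollary \ref{cor:class}.

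Only the preservation of disjointness needs checking. Domains are preserved, so crossing is preserved by Lemma \ref{lem:cross}. For two distinct walls that do not cross, exactly one of the four intersections of halfspaces is empty. If the walls induce different partitions of $Y$, it is the unique one that misses $Y$, and this is preserved. If they induce the same partition, use Corollary \ref{cor:class}(2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Here $\approx$ denotes equality up to an error depending only on $k$ and the HHS. Item (1) has already been proved.

\subsubsection*{Distances}
Let $p,q\in H(F)$, and apply Proposition \ref{prop:overlap} with $F'=\{p,q\}$. By (B3), every wall of $\WW(p,q)$ splits $F$. Hence
\[
d_{\QQ_F}(\Psi_F(p),\Psi_F(q))\approx|\WW(p,q)|.
\]
By Lemma \ref{lem:count}, $\Psi_F|_{H(F)}$ is a quasi-isometric embedding whose multiplicative constant is independent of $k$.

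\subsubsection*{Medians and gates}
By Lemma \ref{lem:few} and \eqref{eq:linear}, for any $p$ at most $C_0kN_1$ cuts of $\WW(F)$ have $|h_c(p)|\le\ep$. By (B3), a wall separating $\Psi_F(\mu(x,y,z))$ from the median of $\Psi_F(x),\Psi_F(y),\Psi_F(z)$ has this property for $p=\mu(x,y,z)$. So $\Psi_F$ coarsely preserves medians. In the same way, $\Psi_F(\gate_Fx)\approx\Psi_F(x)$.

\subsubsection*{Coarse surjectivity}
Let $v$ be a vertex. Each hyperplane adjacent to $v$ separates $v$ from some $\psi_F(f)$, and those that do so for the same $f$ pairwise cross. So there are at most $kr$ of them. Their halfspaces containing $v$ have $v$ as their only common vertex, and any two of these halfspaces share a point of $\Psi_F(\XX)$.

Given $j\ge3$ halfspaces, take three vertices, each lying in all the halfspaces but one, with a different one omitted each time. Their median lies in all $j$. By induction, $v$ is obtained from points of $\Psi_F(\XX)$ by taking medians to depth at most $kr$. Hence $v$ is boundedly close to $\Psi_F(\XX)$, and so to $\Psi_F(H(F))$.

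Let $\Phi_F$ be a quasi-inverse of $\Psi_F|_{H(F)}$. Then $\Phi_F\Psi_F\approx\gate_F$. By the distance formula, $\gate_F(p)\approx p$ whenever all projections of $p$ are boundedly close to geodesics between projections of points of $F$. This applies to the median of three points of $H(F)$. Items (2) and (3) follow.

\subsubsection*{Stability}
An automorphism $g$ carries our choices for $F$ to admissible choices for $gF$. Since Proposition \ref{prop:overlap} allows arbitrary choices, we may assume that $g$ is the identity. Apply that proposition to $F$ and $F'$.

For points at distance at most $1$, the values of any $h_c$ differ by at most $2E$. Since $|h_c|\ge M$ on $F$ for $c\in\WW(F)$, we have $\VV=\WW(F)$. Likewise $\VV'=\WW(F')$ if $d_{Haus}(F,F')\le1$. Let $\eta$ and $\eta'$ delete the discarded walls, of which there are at most $4C_0N_3k$ on each side.

A vertex of $\RR$ determines an orientation of the remaining walls of $\VV'$. Extend it to $\WW(F')\setminus\VV'$ by choosing the sides that contain $F$. The chosen halfspaces pairwise intersect, because both sides of every wall in $\VV'$ meet $F$. This defines $\sigma$. It is an isomorphism onto an intersection of halfspaces of $\RR'$, which is convex. This proves (4). Item (5) holds because $|h_c|\ge M$ on $F\cup F'$ for the remaining cuts of $\VV$ and $\VV'$, and $|h_c|\ge M$ on $F'$ for the cuts of $\WW(F')\setminus\VV'$.

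Define $\Phi_0$ and $\Phi_0'$ by composing $\Phi_F$ and $\Phi_{F'}$ with arbitrary sections of $\eta$ and $\eta'$. The first two relations in (6) are immediate. For the third, let $v\in\QQ_F$ and $p=\Phi_F(v)$. A cut of $\WW(F')\setminus\VV'$ has $|h_c|\ge M-2E$ on $F$, so by (B3) it has $p$ on the same side as $F$. Together with the last assertion of Proposition \ref{prop:overlap}, this gives $\sigma\eta\Psi_F(p)\approx\eta'\Psi_{F'}(p)$. Therefore
\[
\Phi_0'\sigma\eta(v)\approx\Phi_{F'}\Psi_{F'}(p)\approx\gate_{F'}(p)\approx p\approx\Phi_0\eta(v).
\]
This completes the proof. \qed

\subsection{Optimality}

Let $\XX$ be the $3$-regular tree, with one domain. Consider any models satisfying (1)--(4) with multiplicative constant $C$, and with at most $N$ deletions for sets of $k\ge2$ points. Take $k$ distinct rays from a basepoint, and let $F_j$ consist of their points at time $j$.

The number of edges of the tree $\QQ_{F_j}$ increases by at most $N$ when $j$ increases by $1$. This tree contains $k$ vertices at mutual distances at least $2j/C-O(1)$, so it has at least $kj/C-O(1)$ edges. Letting $j\to\infty$ gives $N\ge k/C$. This completes the proof of Theorem \ref{A}.

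\section{Proofs of the applications}\label{s:app}

\subsection{Metrics: Proof of Corollary \ref{B}}

This deduction follows \cite[Section 3]{DMS25}. Give all cube complexes their CAT(0) metrics. Then convex embeddings are isometric, and deleting a hyperplane changes distances by at most $1$ \cite[Lemmas 3.1 and 3.2]{DMS25}.

Let $\hat d(x,y)$ be the distance between the images of $x$ and $y$ in $\QQ_{\{x,y\}}$. It is symmetric and invariant, because $\WW(x,y)$ is canonical. It is comparable to $d(x,y)$ by Lemma \ref{lem:count} and the dimension bound. If $x,y\in F$, then Theorem \ref{thm:main} for $\{x,y\}\subset F$ shows that $\hat d(x,y)$ is within $2C|F|$ of the distance between $\psi_F(x)$ and $\psi_F(y)$.

Taking $|F|\le3$, we see that $\hat d$ becomes a metric after adding a constant to its values on distinct points. The maps $\psi_F$ are the required embeddings. Comparing $F$ with $F\cup\{\Phi_F(u),\Phi_F(v)\}$ and using (6) shows that $\Phi_F$ preserves distances up to bounded additive error. Taking $|F|=2$, the metric is roughly geodesic. Its asymptotic cones are therefore complete and geodesic, and each of their four-point subsets embeds isometrically in a CAT(0) space. So they are CAT(0) \cite[II.3.9]{BH}. \qed

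\subsection{Cylinders: Proof of Theorem \ref{C}}

Applying the following theorem to a Cayley graph gives Theorem \ref{C}. Its conclusion is the definition of globally stable cylinders; see \cite{RS,PSZ}.

\begin{theorem}
Let $X$ be the vertex set of a connected hyperbolic graph of bounded valence. There are constants $c_0,k,R'$ and sets $C(x,y)=C(y,x)\subset X$, equivariant under all graph automorphisms, with the following properties.
\begin{enumerate}
\item For every geodesic from $x$ to $y$, the set $C(x,y)$ contains its vertices and lies in its $c_0$-neighborhood.
\item For all $x,y,z$, the sets $C(x,y)$ and $C(x,z)$ agree on the ball $B(x,(y|z)_x)$ outside a union of $k$ balls of radius $R'$.
\end{enumerate}
\end{theorem}

\begin{proof}
For small $\lambda>0$, the usual chain construction \cite[III.H.3.21]{BH} gives an equivariant family of metrics $\varrho_v$ on $X$, for $v\in X$, with
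\[
\tfrac12e^{-\lambda(x|y)_v}\le\varrho_v(x,y)\le e^{-\lambda(x|y)_v}\qquad(x\ne y).
\]
Let $R$ be a large integer, and put $\Lambda=e^{\lambda R/2}$ and $d_v=\Lambda\varrho_v$. We define a projection system with $E=1$. Take $\fS=X$ and $\CC v=(X,d_v)$, put $\pi_v(x)=x$ and $\rho^w_v=w$, and declare $v\tr w$ when $d(v,w)\ge R$.

Note that $d_v(x,y)\le1$ whenever $(x|y)_v\ge R/2$. So (P1) follows from the identity $(w|x)_v+(v|x)_w=d(v,w)$. If $u,w\tr v$ and $d_v(u,w)>1$, then $(u|w)_v<R/2$. Hence $d(u,w)>R$, and (P2) follows from (P1). Local finiteness gives (P3).

Take $K_0=\Lambda/8$. There is $c_0$, independent of $R$, such that $d_v(x,y)\ge K_0$ forces $v$ to lie within $c_0$ of every geodesic from $x$ to $y$. Hence a ball of radius $2R$ contains at most $cR$ elements of any $P(u,y)$, for an integer $c$ independent of $R$.

We claim that there is no obstruction of height $n=2cR+2$. Given one, some $j\ge cR+2$ has $d(u_j,u_n)>2R$. Then no witness for $u_j$ is of type ($\beta$), since it would be within $R$ of both $u_j$ and $u_n$. So each of $C_1,\dots,C_{j-1}$ has an element within $R$ of $u_j$. These are more than $cR$ distinct elements, a contradiction.

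Thus Theorem \ref{thm:proj} applies with $K_1=\Lambda/8+O(R)$. Since $\Lambda$ is exponential in $R$, we can fix $R$ with $K_1+1\le\Lambda/4-5$. Put $C(x,x)=\{x\}$, and for $x\ne y$ put
\[
C(x,y)=\{v:\ \operatorname{diam}_{d_v}(S_v(x)\cup S_v(y))\ge\Lambda/4\}.
\]
This diameter lies between $d_v(x,y)$ and $d_v(x,y)+4$. Vertices $v$ on a geodesic from $x$ to $y$ have $d_v(x,y)\ge\Lambda/2$, and (1) follows.

For (2), we may assume that $x,y,z$ are distinct. Let $v\in C(x,y)\setminus C(x,z)$ with $d(x,v)\le(y|z)_x$. If $d(x,v)>(y|z)_x-R/2$, then $v$ is within $R/2+2c_0$ of the point of $[x,y]$ at distance $(y|z)_x$ from $x$. Otherwise $(y|z)_v\ge R/2$, so $d_v(y,z)\le1$. Then $d_v(x,y),d_v(x,z)\ge K_1+1$, and $S_v(y)\ne S_v(z)$. By Theorem \ref{thm:proj}(2), the vertices of this second kind are covered by $n+2$ balls of radius $R$. The set $C(x,z)\setminus C(x,y)$ is handled symmetrically.
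\end{proof}

\section{Models that cannot be stabilized}\label{s:ex}

In a coarse median space \cite{Bow} of rank two, we take the hull of $F$ to be $J(J(F))$, where $J(A)=\{\mu(a,b,x):a,b\in A,\ x\text{ arbitrary}\}$. In a CAT(0) square complex this is the convex hull. The precise form of Theorem \ref{D} is as follows.

\begin{theorem}
There is a coarse median space $X$ of rank two that has models satisfying (1)--(3) of Theorem \ref{thm:main} with $r=2$. However, no choice of models of bounded dimension for its two-point sets satisfies (2), (4) and (6) with uniform constants, even for $g=1$ and $d_{Haus}(F,F')\le1$.
\end{theorem}

\begin{proof}
Let $Z_n=[0,1]^n\times\mathbb R$ with the metric $e^{2t}|ds|^2+dt^2$, a convex subset of $\mathbb H^{n+1}$. On $Z_n$ define the $1$-Lipschitz function
\[
f(s,t)=\tfrac12\sum_{i=1}^n\max\{0,\ ns_i-|t-10ni|\}.
\]
Glue all the $Z_n$ at their origins to form a hyperbolic space $Z$. Put
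\[
X=\{(p,q)\in Z\times Z:\ d(p,q)\le f(p)\},
\]
with the $\ell^1$ metric. A pair that violates this inequality by a bounded amount is boundedly close to $X$, as one sees by moving $q$ towards $p$.

\smallskip\noindent\emph{Existence of models.}
Here all errors depend only on $|F|$. Approximate the geodesics between the coordinates of points of $F$ by a finite simplicial tree $T$, with additive error. On $T$, the function $f$ is close to a $1$-Lipschitz function $f_T\ge1$. After adding a constant to $f_T$, we may regard $F$ as a subset of
\[
Y=\{(p,q)\in T^{(0)}\times T^{(0)}:\ d(p,q)\le f_T(p)\}.
\]
If $(p,q)$ is the median of three points $(p_i,q_i)\in Y$, then for some $i$ the points $p_i,p,q,q_i$ lie in this order on a geodesic. Hence $d(p,q)\le f_T(p_i)-d(p_i,p)\le f_T(p)$. So $Y$ is a median subalgebra of $T\times T$. It is connected, since each point can be moved to the diagonal. It is therefore the vertex set of an isometrically embedded CAT(0) square complex. This shows that the coordinatewise median, adjusted by a bounded amount, is a coarse median of rank two on $X$.

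Let $T_1,T_2\subset T$ be spanned by the first and second coordinates of $F$. The nearest-point retraction of $T\times T$ onto $T_1\times T_2$ sends any $y$ to a point $\mu(\mu(a,a',y),\mu(b,b',y),y)$ with $a,a',b,b'\in F$. So it preserves $Y$, and the convex subcomplex $Y\cap(T_1\times T_2)$ of $Y$ maps close to the hull of $F$. Conversely, a point of the hull is close to both $T_1\times T_2$ and $Y$, and hence, by the retraction, to their intersection. This subcomplex is the required model.

\smallskip\noindent\emph{Rectangles.}
A \emph{rectangle} in a median algebra is a quadruple $(v_1,\dots,v_4)$ in which each term is between its two cyclic neighbors. For any quadruple, put
\[
u_1=\mu(v_4,v_1,v_2),\quad u_3=\mu(v_2,v_3,v_4),\quad u_2=\mu(u_1,v_2,u_3),\quad u_4=\mu(u_1,v_4,u_3).
\]
Then $(u_i)$ is a rectangle, equal to $(v_i)$ if that was already one. It suffices to check this in $\{0,1\}$, where it is immediate. We call $(u_i)$ the \emph{straightening} of $(v_i)$. Straightening commutes with hyperplane deletion, and commutes coarsely with coarsely median maps.

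\smallskip\noindent\emph{Instability.}
Suppose that stable models exist, with at most $N$ deletions, and with dimension and all other constants at most $K$. Below, $O(1)$ depends only on $K$, and we choose first $m\gg K$ and then $n\gg m,N$.

For $s\in[0,1]^n$, let $F_s$ consist of the two diagonal points of $X$ over $(s,0)$ and $(s,10n(n+1))$. Taking $t$-coordinates identifies its hull, up to bounded error, with the band
\[
\{(t,t')\in[0,10n(n+1)]^2:\ |t-t'|\le f(s,t)\}.
\]
We regard the model $\QQ_s$ of $F_s$ as mapping to this band. Call a rectangle in $\QQ_s$ \emph{wide} if $m$ pairwise disjoint hyperplanes separate $v_1$ from $v_2$, and $m$ pairwise disjoint hyperplanes separate $v_2$ from $v_3$.

The image of a wide rectangle is within $O(1)$ of an axis-parallel rectangle with sides $a,b\ge m/K-O(1)$. One of its corners has $|t-t'|\ge(a+b)/2$, so $f(s,t)\ge(a+b)/2-O(1)>0$ there. Since $f\le n/2$, the whole image has coordinates within $3n$ of $10ni$ for a unique $i$, and $s_i>0$. We say that the rectangle is \emph{at} $i$.

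Let $b_i(s)=1$ if $\QQ_s$ has a wide rectangle at $i$, and $b_i(s)=0$ otherwise. Thus $b_i(s)=0$ when $s_i=0$. When $s_i=1$, the band contains a square of side $n/4$ centered at $(10ni,10ni)$. Pulling back its corners and straightening gives a rectangle with sides at least $n/4K-O(1)$. It is wide by Dilworth's theorem, so $b_i(s)=1$.

For each $i$ with $b_i(s)=1$, fix a wide rectangle $R_i$ at $i$, together with its $2m$ hyperplanes. No hyperplane $H$ is used for three indices $i<j<l$. If it were, the carrier of $H$ would meet a side of $R_i$ and a side of $R_l$. Every corner of $R_j$ is coarsely between two such points, and so is within $O(1)$ of the carrier, which is convex. But at least $(m-1)/2$ hyperplanes separate $H$ from some corner of $R_j$.

Now let $s,s'$ be so close that $d_{Haus}(F_s,F_{s'})\le1$. Suppose that $\eta$ deletes none of the hyperplanes fixed for $R_i$. Lift the corners of $\sigma\eta(R_i)$ to $\QQ_{s'}$ and straighten. The result still maps onto $\sigma\eta(R_i)$, so it is wide, and it is at $i$ by (6). By the previous paragraph, this applies to all but $2N$ of the $R_i$. By symmetry, the vectors $b(s)$ and $b(s')$ differ in at most $4N$ coordinates.

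Finally, triangulate $[0,1]^n$ so finely that this holds for any two vertices of a simplex, and extend $b$ affinely from the vertices. By the Poincar\'e--Miranda theorem, some point maps to $(\frac12,\dots,\frac12)$. Choose two vertices of its simplex independently, with probabilities given by its barycentric coordinates. Their images differ in $n/2$ coordinates on average. So $n\le8N$, a contradiction.
\end{proof}

\end{document}
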